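\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{\bf Theorem}[section]
\newtheorem{df}[thm]{\bf Definition}
\newtheorem{prop}[thm]{\bf Proposition}
\newtheorem{cor}[thm]{\bf Corollary}
\newtheorem{lem}[thm]{\bf Lemma}
\newtheorem{rem}[thm]{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\pf}{\noindent{\bfseries Proof. }}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\ot}{\otimes}
\newcommand{\La}{\Lambda}
\newcommand{\dd}{\mf{d}}
\newcommand{\hd}{\mathbin{\nabla}}
\newcommand{\be}{{\bf e}}
\newcommand{\bT}{{\bf T}}
\newcommand{\br}{{\bf r}}
\newcommand{\one}{{\bf 1}}
\newcommand{\tB}{\widetilde{B}}
\newcommand{\Jex}{J_{\rm ex}}
\newcommand{\Jfr}{J_{\rm fr}}
\newcommand{\Exp}{\operatorname{Exp}}
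\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}

\begin{document}

\title[Factorization and mutation of real representations]
{Factorization and mutation of real representations of quantum affine algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every real simple module in the Hernandez--Leclerc category of a quantum affine algebra of arbitrary type is a monomial in some monoidal seed. In each of the standard subcategories of finite rank, every maximal commuting family of real prime modules is a seed: it has full rank, it gives positive Laurent expansions, and it mutates by the rule of Fomin and Zelevinsky. It follows that real simple modules factor uniquely into primes. The conjecture of Hernandez and Leclerc on real modules is reduced to the connectedness of an exchange graph, which we verify in the elliptic cases. In untwisted types, we also show that the number of prime factors of a real simple module is the dimension of its space of self-extensions.
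\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\mf g$ be an affine Kac--Moody algebra and let $\cC$ be the category of finite-dimensional integrable modules over the quantum affine algebra $U'_q(\mf g)$. Every simple object of $\cC$ arises from fundamental modules by fusion, that is, as the image of a product of $R$ matrices \cite{Kas}. Kwon and Lee \cite{KL} showed that fusion also produces irreducible modules from the infinite-dimensional $q$-oscillator representations of type $A$, labelled by the same parameters as the finite-dimensional ones (see \cite{KLO1,KLO2} for orthosymplectic types). Their proof of irreducibility rests on the fact that the $R$ matrix of a fundamental representation with itself is the identity, so that the arguments for real modules in \cite{KKKO15,KK} apply. Fusion lists the simple modules, but it does not say how they multiply. That problem is open already in $\cC$, and it is the subject of this paper.

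A simple module is {\em real} if its tensor square is simple, and a non-trivial simple module is {\em prime} if it is not a tensor product of two non-trivial modules. For $\widehat{\mf{sl}}_2$, Chari and Pressley \cite{CP91} showed that every simple module is real and is a product of primes in a unique way. They began the study of factorization in higher rank in \cite{CP97}, and Leclerc \cite{Le} found that non-real modules occur there.

Hernandez and Leclerc \cite{HL10} conjectured that the real simple modules in suitable subcategories of $\cC$ are exactly the cluster monomials of an explicit cluster algebra. That cluster monomials are real simple modules was proved by Qin \cite{Q} in simply-laced types, and by Kashiwara, Kim, Oh and Park \cite{KKOP20,KKOP24} in general. The converse is open; see \cite{HL21} for a survey. It asserts that every real simple module is {\em reachable} from a seed of Kirillov--Reshetikhin modules. The known results on factorization \cite{GLS13} and on Laurent expansions \cite{KK} concern reachable modules. To our knowledge, it was not known whether an arbitrary real simple module belongs to any seed, or even whether its prime factors are well defined.

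Our aim is to establish the cluster theory of real simple modules without assuming reachability.

We now describe the results. Let $\mf g$ be of any affine type, and let $\cS=\cC^{[a,b]}$ be one of the subcategories of finite rank introduced in \cite{KKOP24}. These include the categories $\cC_\ell$ of \cite{HL10}, and their union is the Hernandez--Leclerc category $\cC^0$. Two simple modules {\em commute} if their tensor product is simple. We call a maximal commuting family $T=(T_j)$ of real prime modules in $\cS$ a {\em cluster}. This definition does not refer to an initial seed.

The first main result (Theorems \ref{thm:cluster} and \ref{thm:mutation}) says that every cluster is a monoidal seed. It has as many members as there are fundamental modules in $\cS$, and the class of every simple module is a Laurent polynomial in the $[T_j]$ with non-negative coefficients. Each non-frozen member $T_k$ can be exchanged for exactly one other real prime $T'_k$, and there is an exact sequence
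\begin{equation}\label{eq:intro exchange}
0\longrightarrow \bigotimes_{b_{jk}>0}T_j^{\ot b_{jk}}\longrightarrow T_k\ot T'_k\longrightarrow \bigotimes_{b_{jk}<0}T_j^{\ot -b_{jk}}\longrightarrow 0 .
\end{equation}
The matrix $(b_{jk})$ has skew-symmetric principal part and changes by matrix mutation. Thus {\em every real simple module in $\cS$ is a cluster monomial for some cluster structure on the Grothendieck ring}. The conjecture of Hernandez and Leclerc becomes the statement that the exchange graph of all clusters is connected. We prove this when the $g$-vector fan is dense (Theorem \ref{thm:dense}). This covers the categories of elliptic cluster type, among them those attached to the Grassmannians ${\rm Gr}(3,9)$ and ${\rm Gr}(4,8)$.

The second main result (Theorem \ref{thm:factorization}) concerns factorization. The class of a real prime module is an absolutely irreducible polynomial in the classes of the fundamental modules. Hence the real prime factors of any simple module are uniquely determined, and {\em every real simple module has a unique factorization into primes}.

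The third (Theorem \ref{thm:ext}) is homological. If $\mf g$ is untwisted and $V$ is a real simple module, then
\begin{equation}\label{eq:intro ext}
\dim \Ext^1_{\cC}(V,V)=\text{the number of prime factors of $V$, counted with multiplicity}.
\end{equation}
Chari, Moura and Young \cite{CMY} proposed that a simple module is prime if and only if this dimension is one, and verified it for $\widehat{\mf{sl}}_2$ and for certain families in higher rank. Formula \eqref{eq:intro ext} proves their criterion for all real modules. We are not aware of an earlier proof even for reachable modules.

Two questions remain open. We do not prove that the exchange graph is connected in general, and we do not prove uniqueness for the factorization of a product of non-real primes.

The key step is to complete a given real module $M$ to a cluster. We replace each module $X_j$ of the initial seed by the head of $M^{\ot n}\ot X_j$ for large $n$, and then extract prime factors using unique factorization in the Grothendieck ring. This is a monoidal version of the Bongartz completion \cite{Bo}, and our first result is the counterpart of the theory of maximal rigid modules in \cite{GLS06,AIR}. Heads of products with high powers of a real module were used in \cite{KK,KKOP21,KKOP24L}, where one also finds the degree vectors of Section \ref{sec:mutation}. The use of units in a localization is modelled on \cite{GLS13}. Our tools throughout are the $R$ matrix invariants of \cite{KKKO15,KKKO18,KKOP20}.

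Here is the plan. Section \ref{sec:prelim} states the results that we quote. In Section \ref{sec:clusters} we construct clusters and prove unique factorization. In Section \ref{sec:mutation} we prove \eqref{eq:intro exchange}, discuss the conjecture of Hernandez and Leclerc, and obtain a formula for the poles of $R$ matrices. Section \ref{sec:ext} contains the proof of \eqref{eq:intro ext}.

\section{Preliminary}\label{sec:prelim}

\subsection{Notations}
The base field $\Bbbk$ is the algebraic closure of $\C(q)$ in $\bigcup_{m}\C(\!(q^{1/m})\!)$, and $\Z_+$ is the set of non-negative integers. We write:
\begin{itemize}
\item[$\bullet$] $K(\cC)$ : the Grothendieck ring of $\cC$, and $K_\C(\cC)=\C\ot K(\cC)$,
\item[$\bullet$] $L(m)$ : the simple module whose highest weight is the dominant monomial $m$, and $m_L$ : the highest monomial of a simple module $L$,
\item[$\bullet$] $M_z$ : the twist of a module $M$ by the spectral parameter $z$,
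\item[$\bullet$] $M^n=M^{\ot n}$.
\end{itemize}
The ring $K(\cC)$ is the polynomial ring in the classes of the fundamental modules, and $L(mm')$ is a composition factor of $L(m)\ot L(m')$ \cite{FR,He}. In particular, if $L$ is simple, then an identity $[L]=[M_1]\cdots[M_s]$ between classes of modules means that $L\cong M_1\ot\dots\ot M_s$, in any order. We then call each $M_i$ a {\em factor} of $L$. A factor of a real module is real. Every simple module is a tensor product of primes, by induction on the dimension.

\subsection{$R$ matrices and real modules}
Let $M$ and $N$ be simple. The modules $M_z\ot N$ and $N\ot M_z$ are simple and isomorphic for generic $z$. Rescale the $R$ matrices between them, in both directions, so that they are regular and non-zero at $z=1$. Their composition is a scalar, and its order of vanishing at $z=1$ is denoted by $\dd(M,N)\in\Z_+$. In \cite{KKOP20}, an integer $\La(M,N)$ is defined from the universal $R$ matrix. It satisfies
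\[
\La(M,N)+\La(N,M)=2\dd(M,N).
\]

\begin{thm}[{\cite[Section 3]{KKKO15}, \cite[Sections 3 and 4]{KKOP20}}]\label{thm:R}
Let $L,M,N$ be simple modules, and let $S$ be a composition factor of $M\ot N$.
\begin{itemize}
\item[(1)] We have $\La(L,S)\le\La(L,M)+\La(L,N)$ and $\La(S,L)\le\La(M,L)+\La(N,L)$. Both are equalities if $M\ot N$ is simple.

\item[(2)] $M$ is real if and only if $\End(M\ot M)=\Bbbk$. In this case, every $M^n$ is real simple, and $M$ commutes with $N$ if and only if $\dd(M,N)=0$.

\item[(3)] Suppose that $M$ is real. Then $M\ot N$ and $N\ot M$ have simple heads $M\hd N$ and $N\hd M$, and the socle of $M\ot N$ is $N\hd M$. Each of the two heads occurs once in $M\ot N$, and they are isomorphic if and only if $M$ and $N$ commute. The maps $N\mapsto M\hd N$ and $N\mapsto N\hd M$ are injective on isomorphism classes. For one of the two duals $\mc DM$ of $M$, we have $(M\hd N)\hd \mc DM\cong N$.

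\item[(4)] Suppose that $L$ is real and $S$ is a quotient of $M\ot N$. The first inequality in {\rm (1)} is an equality if $L$ commutes with $M$, and the second is an equality if $L$ commutes with $N$.

\item[(5)] Suppose that $M$ is real. Then $\La(M,S)<\La(M,N)$ unless $S\cong M\hd N$, and $\La(S,M)<\La(N,M)$ unless $S\cong N\hd M$.
\end{itemize}
\end{thm}

Part (5) is the quantum affine version of \cite[Theorem 4.1.1]{KKKO18}. By (1) and (2), a tensor product of pairwise commuting real simple modules is real simple, and it commutes with a simple module $N$ if and only if each of its factors does. If a real simple module commutes with $M$ and $N$, then it commutes with every composition factor of $M\ot N$. By (3), we have
\begin{equation}\label{eq:assoc}
M\hd(M'\hd N)\cong (M\ot M')\hd N
\end{equation}
for commuting real simple modules $M$ and $M'$.

\subsection{Monoidal categorification}\label{subsec:windows}
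Let $\cC^0\subset\cC$ be the Hernandez--Leclerc subcategory \cite{HL10,KKOP24}. It is stable under duality, and we call its twists by spectral parameters the {\em components} of $\cC$. Every simple module is a tensor product of simple modules from distinct components, and simple modules from distinct components commute.

Enumerate the fundamental modules of $\cC^0$ as $(V_k)_{k\in\Z}$ by an admissible sequence in the sense of \cite{KKOP24}. For integers $a\le b$, let $\cC^{[a,b]}$ be the smallest full subcategory which contains the trivial module and $V_a,\dots,V_b$, and is closed under subquotients, extensions and tensor products. Every module in $\cC^0$ lies in some $\cC^{[a,b]}$. We fix
\[
\cS=\cC^{[a,b]},\qquad\text{so that}\quad K(\cS)=\Z\big[[V_a],\dots,[V_b]\big].
\]

\begin{thm}[{\cite[Theorem 8.1]{KKOP24}}]\label{thm:KKOP}
There exist a set $J=\Jex\sqcup\Jfr$ with $b-a+1$ elements, a commuting family $X=(X_j)_{j\in J}$ of real simple modules in $\cS$, and a $J\times\Jex$ exchange matrix $\tB=(b_{jk})$ with the following properties.
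\begin{itemize}
\item[(1)] $K(\cS)$ is the cluster algebra with initial seed $(([X_j])_{j\in J},\tB)$, where the frozen variables are not inverted. All cluster monomials are classes of real simple modules.
\item[(2)] $\sum_{j\in J}\La(X_i,X_j)b_{jk}=-2\delta_{ik}$ for $i\in J$ and $k\in\Jex$.
\end{itemize}
\end{thm}

Let $(\be_j)$ be the standard basis of $\Z^J$, and put $\one=\sum_j\be_j$. For a commuting family $T=(T_j)_{j\in J}$ of real simple modules and $c\in\Z_+^J$, we put $|c|=\sum_jc_j$ and
\[
T^c=\bigotimes_{j\in J}T_j^{c_j},\qquad \bT=T^{\one}.
\]
We call $T^c$ a {\em monomial} in $T$. For $c\in\Z^J$, we write $[T]^c=\prod_j[T_j]^{c_j}$.

\section{Clusters of real prime modules}\label{sec:clusters}

\subsection{Division and projection}
We first show that divisibility by a real module can be tested in the Grothendieck ring.

\begin{lem}\label{lem:division}
Let $M$ be a real simple module, $S$ a simple module, and $f\in K_\C(\cC)$. If $[M]f=[S]$, then $f=[N]$ for a simple module $N$, and $S\cong M\ot N$.
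\end{lem}
\pf Write $f=\sum_Nc_N[N]$ in the basis of simple classes. Let $\lambda$ and $\mu$ be the maxima of $\La(M,N)$ and $\La(N,M)$ over all $N$ with $c_N\ne0$. By Theorem \ref{thm:R}(4) and (5), no simple module $S'$ with $\La(M,S')>\lambda$ occurs in $[M]f$, and those with $\La(M,S')=\lambda$ contribute
\[
\sum_{\La(M,N)=\lambda}c_N[M\hd N].
\]
There is no cancellation in this sum, by Theorem \ref{thm:R}(3). Hence $S\cong M\hd N$ for some $N$ with $c_N\neq0$.

The same argument with the modules $N\hd M$ shows that $\La(S,M)=\mu\ge\La(N,M)$. So $S\cong N\hd M$ by Theorem \ref{thm:R}(5), and $M$ commutes with $N$. Therefore $[M]f=[M][N]$, and $f=[N]$.
\qed

\begin{lem}\label{lem:projection}
Let $M$ be a real simple module.
\begin{itemize}
\item[(1)] If $N$ is simple and $n\ge\dd(M,N)$, then every composition factor of $M^n\ot N$ commutes with $M$.
\item[(2)] Let $Y$ and $Y'$ be commuting real simple modules, and suppose that $Z=M^n\hd Y$ and $Z'=M^{n'}\hd Y'$ commute with $M$. Then $Z$ and $Z'$ are real, they commute, and
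\[
Z\ot Z'\cong M^{n+n'}\hd(Y\ot Y').
\]
\end{itemize}
\end{lem}
\pf (1) If $\dd(M,N)>0$, then the head and the socle of $M\ot N$ are not isomorphic. By Theorem \ref{thm:R}(1) and (5), every composition factor $S$ of $M\ot N$ then satisfies
\begin{equation}\label{eq:drop}
\dd(M,S)<\dd(M,N).
\end{equation}
The assertion follows by induction.

(2) We have surjections
\[
M^{n'}\ot M^n\ot Y\ot Y'\twoheadrightarrow M^{n'}\ot Z\ot Y'\cong Z\ot M^{n'}\ot Y'\twoheadrightarrow Z\ot Z'.
\]
The module on the left has simple head $H=M^{n+n'}\hd(Y\ot Y')$, which occurs in it once. So the same is true of $Z\ot Z'$. A module with this property has only scalar endomorphisms. Taking $Y'=Y$ and $n'=n$, we see from Theorem \ref{thm:R}(2) that $Z$ is real, and likewise $Z'$ is real. By symmetry, $Z'\ot Z$ also has head $H$. Hence $Z$ and $Z'$ commute by Theorem \ref{thm:R}(3).
\qed

\subsection{Completion of a commuting family}

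\begin{df}
{\rm A {\em cluster} of $\cS$ is a maximal family of pairwise non-isomorphic, pairwise commuting real prime modules in $\cS$.}
\end{df}

\begin{thm}\label{thm:cluster}
Every commuting family of pairwise non-isomorphic real prime modules in $\cS$ is contained in a cluster, and every real simple module in $\cS$ is a monomial in a cluster. Each cluster $T$ has the following properties.
\begin{itemize}
\item[(1)] It has exactly $|J|$ members. Their classes are algebraically independent, and irreducible in $K_\C(\cS)$.
\item[(2)] A simple module in $\cS$ commutes with $\bT$ if and only if it is a monomial in $T$.
\item[(3)] The class of every simple module in $\cS$ is a Laurent polynomial in the $[T_j]$ with coefficients in $\Z_+$.
\end{itemize}
\end{thm}
\pf Let $M$ be a real simple module in $\cS$. Choose $n\ge\max_j\dd(M,X_j)$ and put $Z_j=M^n\hd X_j$. By Lemma \ref{lem:projection} and \eqref{eq:assoc}, the modules $M$ and $Z_j$ $(j\in J)$ are real and commute pairwise, and
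\begin{equation}\label{eq:project monomial}
M^p\hd X^c\cong M^{p-n|c|}\ot Z^c\qquad(c\in\Z_+^J,\ p\ge n|c|).
\end{equation}
Put $W=M\ot Z^{\one}$. Let $\Gamma$ be the multiplicative group generated by $[M]$ and the $[Z_j]$ in the fraction field of $K(\cS)$.

\smallskip
{\em Step 1}. We claim that $[Y]\in\Gamma$ for every simple module $Y$ in $\cS$ which commutes with $W$.

By the Laurent phenomenon, $[Y][X^d]$ is a polynomial in the $[X_j]$ for some $d\in\Z_+^J$. The monomials in $X$ are simple, so every composition factor of $Y\ot X^d$ is a monomial in $X$. In particular, $Y\hd X^d\cong X^c$ for some $c$. Take $p\ge n\max\{|c|,|d|\}$. Since $Y\ot M^p$ is simple and $X^d$ is real, the module
\[
Y\ot M^p\ot X^d\cong M^p\ot Y\ot X^d
\]
has simple head. By \eqref{eq:project monomial}, the left-hand side maps onto $Y\ot M^{p-n|d|}\ot Z^d$, which is simple. The right-hand side maps onto $M^p\ot X^c$, and hence onto the simple module $M^{p-n|c|}\ot Z^c$. These two simple quotients are isomorphic, which proves the claim.

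\smallskip
{\em Step 2}. Let $R=K_\C(\cS)\big[[W]^{-1}\big]$. By Lemma \ref{lem:projection}(1) and Step 1, $R$ is spanned by $\Gamma$. Finitely many distinct elements of $\Gamma$ become distinct simple classes after multiplication by a high power of $[W]$, so they are linearly independent. Thus $R$ is the group algebra $\C[\Gamma]$. It is a domain of transcendence degree $|J|$. Hence $\Gamma$ is free abelian of rank $|J|$, and $R^\times=\C^\times\times\Gamma$.

\smallskip
{\em Step 3}. Let $f$ be an irreducible factor of $[W]$ in the polynomial ring $K_\C(\cS)$. It is a unit of $R$, so after rescaling we may assume that $f\in\Gamma$. Then $[W^p]f$ is a simple class for large $p$. By Lemma \ref{lem:division}, $f$ is the class of a simple module, which belongs to $\cS$.

Let $T$ be the family of the distinct simple modules obtained in this way. By unique factorization in $K_\C(\cS)$, the classes of its members form a basis of $R^\times/\C^\times\cong\Gamma$. So $T$ has $|J|$ members, and their classes are algebraically independent. The class $[W]$ is a product of positive powers of all of them. Hence the members of $T$ are real, and they commute pairwise. Their classes are irreducible also in $K_\C(\cC)$, which is a polynomial ring over $K_\C(\cS)$, so they are prime.

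A simple module $Y$ in $\cS$ which commutes with $\bT$ commutes with $W$. By Step 1, we have $[Y]=[T]^c$ for some $c\in\Z^J$, and $c\in\Z_+^J$ since $[Y]\in K(\cS)$. Thus $T$ satisfies (1) and (2), and $M$ is a monomial in $T$. Property (3) follows from (2) and Lemma \ref{lem:projection}(1), applied to $\bT$.

\smallskip
{\em Step 4}. Given a finite commuting family of pairwise non-isomorphic real primes in $\cS$, take for $M$ the tensor product of its members. Each member is then a monomial in $T$, and being prime, it belongs to $T$. So every commuting family of this kind has at most $|J|$ members, and the clusters are exactly the families constructed in Step 3.
\qed\medskip

The cluster variables $[X_j]$ are irreducible in $K(\cS)$ by \cite[Theorem 1.3]{GLS13}. So the $X_j$ are prime, and $X$ is a cluster.

\subsection{Unique factorization}

\begin{thm}\label{thm:factorization}
Let $P$ be a real prime module in $\cC$.
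\begin{itemize}
\item[(1)] The class $[P]$ is irreducible in $K_\C(\cC)$.
\item[(2)] For a simple module $L$, the number of times that $P$ occurs in a prime factorization of $L$ is the multiplicity of $[P]$ as a divisor of $[L]$.
\end{itemize}
Hence the real prime factors of a simple module, and the product of its other prime factors, are uniquely determined. In particular, the prime factorization of a real simple module is unique up to order.
\end{thm}
\pf (1) A prime module lies in a single component. After a twist, we may assume that $P$ lies in some $\cS$. It then belongs to a cluster, and Theorem \ref{thm:cluster}(1) applies.

(2) If $P'$ is prime and $[P]$ divides $[P']$, then $P$ is a factor of $P'$ by Lemma \ref{lem:division}, so that $P\cong P'$. The assertion now follows from (1).
\qed

\begin{cor}\label{cor:basis}
For a cluster $T$ of $\cS$, the highest monomials $m_{T_j}$ form a basis of the free abelian group generated by $m_{V_a},\dots,m_{V_b}$. Consequently, if $L(m^r)$ is real for some $r\ge1$, then $L(m)$ is real.
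\end{cor}
\pf For large $n$, the composition factor $L(m_{V_k}m_{\bT}^n)$ of $V_k\ot\bT^n$ is a monomial in $T$. So the $m_{T_j}$ generate the group, whose rank is $|J|$.

For the second assertion, we may treat each component separately, and so assume that $L(m)$ lies in $\cS$. Then $L(m^r)\cong T^c$ for some cluster $T$. By the first assertion, $c$ is divisible by $r$, and $L(m)\cong T^{c/r}$.
\qed

\begin{rem}
{\rm Let $N$ be a maximal unipotent subgroup of a simple algebraic group of type $ADE$. By \cite{HL15}, one of the categories $\cS$ has $K_\C(\cS)\cong\C[N]$, and its simple classes form the dual canonical basis. So the real elements of this basis are the monomials in certain families of exactly $\dim N$ irreducible polynomials. Berenstein and Zelevinsky \cite{BZ} found this description for the whole basis in small rank, and \cite{Le} shows that it fails in general for non-real elements.}
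\end{rem}

\section{Mutation of clusters}\label{sec:mutation}

\subsection{Degree vectors}
In this section, simple modules are understood to lie in $\cS$ unless they are written as duals. By Theorem \ref{thm:KKOP}(1), every simple module is a composition factor of a tensor product of modules whose classes are cluster variables.

We call a real prime {\em frozen} if it commutes with every simple module. For $j\in\Jfr$, the module $X_j$ commutes with all cluster variables, so it is frozen. For $k\in\Jex$, the exchange relation shows that $X_k$ is not frozen. A frozen module belongs to every cluster. We may therefore index each cluster $T$ by $J$ so that its frozen members are $T_j=X_j$ $(j\in\Jfr)$.

Let $T$ be a cluster. We define a skew-symmetric bilinear form $\La_T$ on $\Z^J$ by $\La_T(\be_i,\be_j)=\La(T_i,T_j)$. For a simple module $S$, let $\Exp_T(S)\subset\Z^J$ be the set of exponents in the Laurent expansion of $[S]$ with respect to $T$. Define $g_T(S)\in\Exp_T(S)$ by
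\[
\bT^n\hd S\cong T^{n\one+g_T(S)}\qquad(n\gg0).
\]
This does not depend on $n$, by \eqref{eq:assoc}.

\begin{lem}\label{lem:g}
We have the following.
\begin{itemize}
\item[(1)] The map $g_T$ is injective on isomorphism classes, and $g_T(T^c\hd S)=c+g_T(S)$ for $c\in\Z_+^J$.
\item[(2)] $\La(T_j,S)=\La_T(\be_j,g_T(S))\ge\La_T(\be_j,c)$ for all $j\in J$ and $c\in\Exp_T(S)$.
\item[(3)] If $Y$ and $Y'$ are commuting real simple modules, then
\[
g_T(Y\ot Y')=g_T(Y)+g_T(Y'),\qquad \La(Y,Y')=\La_T(g_T(Y),g_T(Y')).
\]
\end{itemize}
\end{lem}
\pf Part (1) follows from Theorem \ref{thm:R}(3) and \eqref{eq:assoc}. For (2), apply Theorem \ref{thm:R}(1) and (4) to the composition factors of $\bT^n\ot S$.

The first formula in (3) is Lemma \ref{lem:projection}(2). Since $Y'$ commutes with $Y$, Theorem \ref{thm:R}(4) gives
\[
\La(\bT^n\hd Y,Y')=\La(\bT^n,Y')+\La(Y,Y').
\]
By (2), the left-hand side is $\La_T(n\one+g_T(Y),g_T(Y'))$, and the first term on the right is $\La_T(n\one,g_T(Y'))$. This proves the second formula.
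\qed\medskip

The Laurent polynomial ring in the $[X_j]$ is graded by $G=\Z^J/\tB\Z^{\Jex}$, and all cluster variables are homogeneous \cite[Corollary 6.3]{FZ}. Since the Laurent expansions of simple classes have non-negative coefficients, every composition factor of a tensor product of cluster variables is homogeneous. So every simple module $S$ has a degree $\deg S\in G$, and
\begin{equation}\label{eq:deg}
\deg S=\deg Y+\deg Y'\quad\text{for every composition factor $S$ of $Y\ot Y'$}.
\end{equation}
For a cluster $T$, let $\deg_T:\Z^J\to G$ be the homomorphism sending $\be_j$ to $\deg T_j$. By \eqref{eq:deg}, we have $\deg_T g_T(S)=\deg S$.

\begin{prop}\label{prop:lattice}
Let $T$ and $T'$ be clusters.
\begin{itemize}
\item[(1)] The linear map $\phi:\Z^J\to\Z^J$ given by $\be_j\mapsto g_T(T'_j)$ is an isomorphism. It carries $\La_{T'}$ to $\La_T$ and $\deg_{T'}$ to $\deg_T$, and it fixes $\be_j$ for $j\in\Jfr$.
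\item[(2)] For $k\in\Jex$, there is a unique $\beta_k\in\ker\deg_T$ such that
\[
\La_T(\be_j,\beta_k)=-2\delta_{jk}\qquad(j\in J).
\]
If $v\in\ker\deg_T$ and $\La_T(\be_j,v)=0$ for all $j\ne k$, then $v\in\Z\beta_k$.
\end{itemize}
\end{prop}
\pf (1) By Lemma \ref{lem:g}(3), we have $\phi(c)=g_T(T'^{\,c})$ for $c\in\Z_+^J$, and $\phi$ preserves the forms. It preserves degrees, and it fixes the frozen basis vectors. Let $d\in\Z_+^J$. For large $n$, the module $T^d\hd\bT'^{\,n}$ commutes with $\bT'$ by Lemma \ref{lem:projection}(1), so it is a monomial $T'^{\,c}$. Lemma \ref{lem:g}(1) gives $\phi(c)=d+\phi(n\one)$. Hence $\phi$ is surjective, and therefore bijective.

(2) It suffices to show that $v\mapsto-\frac12\La_T(\,\cdot\,,v)$ is an isomorphism from $\ker\deg_T$ onto the group of linear forms $\Z^J\to\Z$ which vanish on $\be_j$ for $j\in\Jfr$. For $T=X$, this is Theorem \ref{thm:KKOP}(2). The general case follows from (1).
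\qed\medskip

Let $\tB(T)$ be the $J\times\Jex$ matrix with columns $\beta_k$. Its principal part is skew-symmetric, because $\La_T(\beta_j,\beta_k)$ is $-2$ times the $k$-th coordinate of $\beta_j$. We have $\tB(X)=\tB$.

\subsection{Exchange relations}
For $v\in\Z^J$, let $[v]_+$ be the vector with coordinates $\max\{v_j,0\}$. We use the same notation for integers.

\begin{thm}\label{thm:mutation}
Let $T$ be a cluster and $k\in\Jex$.
\begin{itemize}
\item[(1)] There is exactly one cluster $T'=\mu_k(T)$ other than $T$ which contains $T_j$ for all $j\ne k$.
\item[(2)] Its new member $T'_k$ satisfies $\dd(T_k,T'_k)=1$, and there is an exact sequence
\[
0\longrightarrow T^{[\beta_k]_+}\longrightarrow T_k\ot T'_k\longrightarrow T^{[-\beta_k]_+}\longrightarrow0.
\]
\item[(3)] $\tB(T')$ is the matrix mutation of $\tB(T)$ in direction $k$.
\end{itemize}
Moreover, when the frozen variables are inverted, $K(\cS)$ is the upper cluster algebra of the seed $(([T_j])_{j\in J},\tB(T))$.
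\end{thm}
\pf Put $M=\bigotimes_{j\ne k}T_j$. Write $g=g_T$, and let $g_k$ be its $k$-th coordinate.

\smallskip
{\em Step 1}. We claim that some simple module commutes with $M$ but not with $T_k$.

Suppose not, and let $Y$ be any simple module. For large $n$, the composition factors of $Y\ot M^n$ commute with $M$, so they are monomials in $T$. Hence every composition factor of $T_k\ot Y\ot M^n$ has $T_k$ as a factor. It follows that $[T_k]$ divides $[T_k\hd Y][M]^n$, and so it divides $[T_k\hd Y]$. By Lemma \ref{lem:division}, we have $T_k\hd Y\cong T_k\ot N$ for a simple module $N$. Then $N\cong Y$ by Theorem \ref{thm:R}(3), so that $Y$ commutes with $T_k$. This is a contradiction, since $T_k$ is not frozen.

\smallskip
{\em Step 2}. Let $S$ be a simple module which commutes with $M$. Then
\begin{equation}\label{eq:shift}
g(M^n\ot S)=g(S)+n(\one-\be_k).
\end{equation}
If $g_k(S)\ge0$, then this vector lies in $\Z_+^J$ for large $n$. Since $g$ is injective, $M^n\ot S$ is then a monomial in $T$, and so is $S$.

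By Step 1, there is therefore a simple module $Y$ commuting with $M$ such that $g_k(Y)=-r<0$. Replace $Y$ by $M^n\ot(T_k^{r-1}\hd Y)$ with $n$ large. It still commutes with $M$, and now $g(Y)=d-\be_k$ with $d\in\Z_+^J$ and $d_k=0$. By Lemma \ref{lem:g}(1), we have $T_k\hd Y\cong T^d$, and hence
\[
Y\cong T^d\hd\mc DT_k .
\]
The modules $T^d$ and $\mc DT_k$ are real, and $Y$ commutes with $T^d$. So $Y$ is real, by Lemma \ref{lem:projection}(2).

The prime factors of $Y$ and the $T_j$ $(j\ne k)$ commute pairwise, and $Y$ is not a monomial in $T$. By Theorem \ref{thm:cluster}, exactly one prime factor $T'_k$ of $Y$ is not among the $T_j$ $(j\neq k)$, and replacing $T_k$ by $T'_k$ gives a cluster $T'\ne T$. By Lemma \ref{lem:g}(3), $g_k(T'_k)$ times a positive integer is $-1$. Hence $g_k(T'_k)=-1$.

If $S$ commutes with $M$ and $g_k(S)=-r<0$, then for large $n$ the vector \eqref{eq:shift} equals $g(T_k'^{\,r}\ot T^c)$ for some $c\in\Z_+^J$ with $c_k=0$. So $S$ is a monomial in $T'$. We conclude that every simple module commuting with $M$ is a monomial in $T$ or in $T'$. This proves (1).

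\smallskip
{\em Step 3}. Let $S$ be a composition factor of $T_k\ot T'_k$. It commutes with $M$. By \eqref{eq:drop}, both $\dd(T_k,S)$ and $\dd(T'_k,S)$ are smaller than $\dd(T_k,T'_k)$, so neither $T'_k$ nor $T_k$ is a factor of $S$. Thus $S$ is a monomial in the $T_j$ with $j\ne k$.

For $j\neq k$, the two inequalities of Theorem \ref{thm:R}(1) for $L=T_j$ add up to $0\le0$. So they are equalities, and $\La(T_j,S)$ does not depend on $S$. Neither does $\deg S$. By Proposition \ref{prop:lattice}(2), the exponents of any two composition factors differ by an integer multiple of $\beta_k$.

Let $T^c$ be the head of $T_k\ot T'_k$. It is the composition factor on which $\La(T_k,\cdot\,)$ is largest. Hence
\begin{equation}\label{eq:exchange poly}
[T_k][T'_k]=[T]^c\,p(y),\qquad y=[T]^{\beta_k},
\end{equation}
where $p$ is a non-constant polynomial with $p(0)=1$.

Consider \eqref{eq:exchange poly} in the factorial ring $K_\C(\cS)\big[[M]^{-1}\big]$. Its units are the non-zero scalar multiples of the Laurent monomials in the $[T_j]$ with $j\ne k$. So the left-hand side is a product of two primes, and each linear factor $y-\gamma$ of $p(y)$ over $\C$ is a non-unit. If $p$ had degree at least $2$, then $[T_k]$ would be a unit times such a factor. It would then be a Laurent polynomial in the $[T_j]$ with $j\ne k$, contrary to algebraic independence. So $p$ has degree $1$.

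The socle of $T_k\ot T'_k$ is therefore $T^{c+\beta_k}$, and it occurs once. Thus $p(y)=1+y$. No $[T_j]$ with $j\ne k$ divides $[T_k][T'_k]$, so $c=[-\beta_k]_+$ and $c+\beta_k=[\beta_k]_+$. Finally, Theorem \ref{thm:R}(4) gives
\[
2\dd(T_k,T'_k)=\La(T_k,T^c)+\La(T^{c+\beta_k},T_k)=-\La_T(\be_k,\beta_k)=2.
\]
This proves (2).

\smallskip
{\em Step 4}. Write $\tB(T)=(b_{ij})$, and let $\beta'_j$ be the columns of $\tB(T')=(b'_{ij})$. By (2), the isomorphism $\phi$ of Proposition \ref{prop:lattice} sends $\be_k$ to $-\be_k+[-\beta_k]_+$ and fixes the other basis vectors. It is an involution which fixes $\beta_k$. The vector $\phi(\beta'_j)$ is the unique element of $\ker\deg_T$ with $\La_T(\phi(\be_i),\phi(\beta'_j))=-2\delta_{ij}$ for all $i$. Hence
\[
\phi(\beta'_k)=-\beta_k,\qquad \phi(\beta'_j)=\beta_j+[-b_{jk}]_+\beta_k\quad(j\ne k).
\]
Applying $\phi$ and using $b_{jk}=-b_{kj}$, we obtain $b'_{ij}=-b_{ij}$ if $k\in\{i,j\}$, and
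\[
b'_{ij}=b_{ij}+[-b_{ik}]_+b_{kj}+b_{ik}[b_{kj}]_+
\]
otherwise. This is matrix mutation, which proves (3).

\smallskip
By Theorem \ref{thm:cluster}(3), the Laurent polynomial ring of any cluster $T$ is $K(\cS)\big[[\bT]^{-1}\big]$. So $K(\cS)$ lies in the upper cluster algebra. Conversely, write an element of the upper cluster algebra as a fraction in lowest terms over the factorial ring $K(\cS)$. Its denominator is a monomial in the $[T_j]$. It is not divisible by $[T_k]$ for $k\in\Jex$, because the element is a Laurent polynomial in $\mu_k(T)$. This proves the last assertion.
\qed

\subsection{The conjecture of Hernandez and Leclerc}
By Theorem \ref{thm:mutation}, the clusters of $\cS$ are the vertices of a regular graph of valency $|\Jex|$, which we call the {\em exchange graph} of $\cS$. The connected component of $X$ consists of the clusters of the cluster algebra in Theorem \ref{thm:KKOP}. We call these clusters, and the monomials in them, {\em reachable}.

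\begin{cor}\label{cor:HL}
Every real simple module in $\cS$ is reachable if and only if the exchange graph of $\cS$ is connected.
\end{cor}
\pf If the graph is connected, then Theorem \ref{thm:cluster} shows that every real simple module is reachable. Conversely, let $T$ be a cluster. If $\bT$ is a monomial in a reachable cluster $T'$, then $T$ and $T'$ have the same members by Theorem \ref{thm:factorization}.
\qed

\begin{thm}\label{thm:dense}
Suppose that the union of the $g$-vector cones of the principal part of $\tB$ is dense in $\mathbb{R}^{\Jex}$. Then the real simple modules in $\cS$ are exactly the cluster monomials of the cluster algebra in Theorem \ref{thm:KKOP}.
\end{thm}
\pf Let $Y$ be a reachable real prime. Then $[Y]=[X]^gF(y)$, where $y_k=[X]^{\beta_k}$, $F$ is a polynomial with constant term $1$, and the projection of $g$ to $\Z^{\Jex}$ is the $g$-vector of $[Y]$ (see \cite[Corollary 6.3]{FZ} and \cite{DWZ}). Since $\La_X(\be_j,\beta_k)=-2\delta_{jk}$, Lemma \ref{lem:g}(2) shows that $g=g_X(Y)$.

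For any cluster $T$, let $\sigma_T\subset\mathbb{R}^{\Jex}$ be the cone spanned by the projections of $g_X(T_k)$ for $k\in\Jex$. It has non-empty interior by Proposition \ref{prop:lattice}(1). By assumption, this interior meets $\sigma_{T'}$ for some reachable $T'$, and the intersection contains a rational point. So there exist $c,c'\in\Z_+^J$ with $c_k>0$ for all $k\in\Jex$, such that $g_X(T^c)$ and $g_X(T'^{\,c'})$ have the same projection. After increasing frozen coordinates of $c$ and $c'$, we may assume that these two vectors are equal. Then $T^c\cong T'^{\,c'}$ by Lemma \ref{lem:g}(1), so $T$ and $T'$ have the same members. Hence $T$ is reachable.
\qed

\begin{cor}
The conjecture of Hernandez and Leclerc holds for $\cC_\ell$ when the finite type of $\mf g$ and the level $\ell$ are $(D_4,2)$, $(A_3,3)$, $(A_2,5)$ or $(A_5,2)$.
\end{cor}
\pf The cluster types are $E_6^{(1,1)}$, $E_7^{(1,1)}$, $E_8^{(1,1)}$ and $E_8^{(1,1)}$, respectively. The $g$-vector fans of these types are dense by the theorem of Plamondon and Yurikusa \cite{PY}.
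\qed

\subsection{Poles of $R$ matrices}
The existence of clusters also determines the poles of an $R$ matrix when one of its two modules is real. For a cluster $T$ and a simple module $S$, define $\check g_T(S)\in\Exp_T(S)$ by $S\hd\bT^n\cong T^{n\one+\check g_T(S)}$ for $n\gg0$. As in Lemma \ref{lem:g}(2), we have
\begin{equation}\label{eq:gcheck}
\La(S,T_j)=\La_T(\check g_T(S),\be_j)\ge\La_T(c,\be_j)\qquad(c\in\Exp_T(S)).
\end{equation}
For reachable modules, the next formula is Cao's description of $\dd$ by the $F$-invariant \cite{Cao}.

\begin{prop}
Let $M$ and $N$ be simple modules in $\cS$, with $M$ real. Then
\[
2\dd(M,N)=\max_{c\in\Exp_X(N)}\La_X(\check g_X(M),c)+\max_{c\in\Exp_X(N)}\La_X(c,g_X(M)).
\]
In particular, $M\ot N$ is simple if and only if the right-hand side vanishes.
\end{prop}
\pf Write $M\cong T^d$ for a cluster $T$. For a non-zero module $E$ in $\cS$, let $\nu(E)$ be the maximum of $\La(M,S)$ over its composition factors $S$. By Lemma \ref{lem:g}(2) and positivity, $\nu(E)$ is the maximum of $\La_T(d,\cdot\,)$ on the exponents of $[E]$ with respect to $T$. So $\nu$ is additive on tensor products. For large $n$, the composition factors of $N\ot X^{n\one}$ are the $X^{n\one+c}$ with $c\in\Exp_X(N)$. Hence
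\[
\La(M,N)=\max_{c\in\Exp_X(N)}\sum_jc_j\La(M,X_j).
\]
By \eqref{eq:gcheck}, this is the first maximum in the statement. Interchanging the roles of Lemma \ref{lem:g}(2) and \eqref{eq:gcheck} shows that $\La(N,M)$ is the second.
\qed

\section{Self-extensions of real simple modules}\label{sec:ext}

In this section $\mf g$ is untwisted, and we write $U=U'_q(\mf g)$.

\subsection{Deformations and Drinfeld polynomials}
Let $A=\Bbbk[t]/(t^{n+1})$, and let $V$ be a simple module with classical highest weight $\lambda$. A {\em deformation} of $V$ over $A$ is a module $E\in\cC$ with a commuting action of $A$, such that $E$ is free over $A$ and $E/tE\cong V$. The space $E_\lambda$ is free of rank one over $A$, and it generates $E$.

As for simple modules, the action of the Cartan currents on $E_\lambda$ is encoded by Drinfeld polynomials $P_{E,i}(x)\in1+xA[x]$, which have the same degrees as those of $V$ and reduce to them modulo $t$ (see \cite[Section 4]{CP01} and \cite{CMY}). They are multiplicative under tensor products over $A$. We normalize the spectral parameter so that the twist by $z\in A^\times$ replaces $x$ by $zx$.

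The following lemma is standard (cf.~\cite{CMY}). It remains valid after any extension of the base field.

\begin{lem}\label{lem:rigid}
Two deformations of $V$ over $A$ with the same Drinfeld polynomials are isomorphic.
\end{lem}
\pf Let $v$ and $v'$ generate $E_\lambda$ and $E'_\lambda$ over $A$, and let $F$ be the $U\ot A$-submodule of $E\oplus E'$ generated by $(v,v')$. By the triangular decomposition, $F_\lambda=A(v,v')$. So $F\cap E$ and $F\cap E'$ have no vector of weight $\lambda$. All their composition factors are isomorphic to $V$, so they vanish. Thus $F$ is the graph of an isomorphism.
\qed\medskip

We identify self-extensions of $V$ with deformations over $\Bbbk[\epsilon]/(\epsilon^2)$. For such a deformation $E$, define a tuple $\delta(E)$ of rational functions by
\[
P_{E,i}(x)=P_{V,i}(x)\big(1+\epsilon\,\delta(E)_i\big).
\]
The map $\delta$ is linear on $\Ext^1_\cC(V,V)$, and it is injective by Lemma \ref{lem:rigid}. It is additive under tensor products.

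For a simple module $L$ and $r\ge1$, put
\[
\pi_r(L)=\Big(\frac1{(r-1)!}\Big(x\frac{d}{dx}\Big)^r\log P_{L,i}(x)\Big)_i .
\]
This is additive in the highest monomial of $L$. For a fundamental module $L$, the only non-zero entry of $\pi_r(L)$ vanishes at $0$, is regular at $\infty$, and has a single pole, of order $r$, at the root of the Drinfeld polynomial. Hence the $\pi_r(L)$ with $L$ fundamental and $r\ge1$ are linearly independent. By partial fractions, $\delta(E)$ is a linear combination of those for which $m_L$ divides $m_V$.

\subsection{Deformation of $R$ matrices}
Fix a real simple module $Q$. Let $E$ be a deformation of a simple module $V$ over $A$. Consider the $U\ot A[[u]]$-modules
\[
\mc M=Q_{e^u}\ot E,\qquad \mc N=E\ot Q_{e^u},
\]
which are free of finite rank over $A[[u]]$. We call a homomorphism between them {\em primitive} if it is non-zero modulo $(t,u)$.

\begin{lem}\label{lem:primitive}
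There exist primitive homomorphisms $\br:\mc M\to\mc N$ and $\br':\mc N\to\mc M$, unique up to units of $A[[u]]$. Their composition is a scalar $D_E\in A[[u]]$, and $D_E$ modulo $t$ vanishes to order $\dd(Q,V)$ at $u=0$.
\end{lem}
\pf The modules $\mc M[u^{-1}]$ and $\mc N[u^{-1}]$ are deformations of the same simple module over $\Bbbk(\!(u)\!)$, with the same Drinfeld polynomials. By Lemma \ref{lem:rigid}, there is an isomorphism $R$ between them. Every homomorphism between them is determined on the highest weight space, so it lies in $A(\!(u)\!)R$.

Let $\mc B$ be the image of $U\ot A[[u]]$ in $\End(\mc M\oplus\mc N)$. It is finite over the complete local ring $A[[u]]$, so idempotents lift modulo its radical. Let $e\in\mc B$ be a primitive idempotent corresponding to the simple module $Q\hd V$. This module occurs once in $Q\ot V$ and once in $V\ot Q$. Hence $e\mc M$ and $e\mc N$ are free of rank one over $A[[u]]$. It is the head of $Q\ot V$, so $\mc M=\mc Be\mc M$ by Nakayama's lemma.

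Multiply $R$ by a unit of $A(\!(u)\!)$ so that it maps $e\mc M$ isomorphically onto $e\mc N$, and call the result $\br$. Then $\br(\mc M)\subset\mc N$, and $\br$ is primitive. Restricting to $e\mc M$, we see that every homomorphism $\mc M\to\mc N$ lies in $A[[u]]\br$. The map $\br'$ is obtained in the same way from $V\hd Q$. The composition $\br'\br$ is a scalar, as one sees on the highest weight space, and the last assertion is the definition of $\dd$.
\qed\medskip

Up to units, the element $D_E$ is compatible with change of $A$, and it has the following two properties:
\begin{equation}\label{eq:D}
D_{E_1\ot_AE_2}=D_{E_1}D_{E_2},\qquad D_{V_{e^\tau}}=(u-\tau)^{\dd(Q,V)}\quad(\tau\in tA).
\end{equation}
In the first formula, $E_1$ and $E_2$ are deformations of commuting simple modules. It holds because the composition $(1\ot\br)(\br\ot1)$, which moves $Q$ past both factors, is primitive by \cite[Corollary 3.11]{KKKO15}, and similarly for $\br'$. The second formula holds because only the ratio of the spectral parameters matters.

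For a self-extension $E$ of $V$, write $D_E=D_0+\epsilon D_1$ and put
\[
\kappa_Q(E)=D_1/D_0\in\Bbbk(\!(u)\!)/\Bbbk[[u]].
\]
This does not depend on the choice of $\br$ and $\br'$. It is additive under tensor products by \eqref{eq:D}, and
\begin{equation}\label{eq:pole bound}
\text{$\kappa_Q(E)$ has a pole of order at most $\dd(Q,V)$.}
\end{equation}

\begin{lem}\label{lem:standard}
Let $L$ be a real simple module, $r\ge1$ and $\gamma\in\Bbbk$. There is a self-extension $E_r(L,\gamma)$ of $L^r$ such that
\[
\delta(E_r(L,\gamma))=\gamma\,\pi_r(L),\qquad \kappa_Q(E_r(L,\gamma))=-\gamma\,\dd(Q,L)\,u^{-r}
\]
for every real simple module $Q$.
\end{lem}
\pf By rescaling $\epsilon$, we may assume that $\gamma=1$. Let $\zeta$ be a primitive $r$-th root of unity, and consider the deformation
\[
F=\bigotimes_{s=0}^{r-1}L_{\exp(\zeta^st)}
\]
of $L^r$ over $\Bbbk[t]/(t^{r+1})$. Its Drinfeld polynomials are $P_{L,i}(x)^r\big(1+t^r\pi_r(L)_i\big)$. By Lemma \ref{lem:rigid}, $F$ is trivial modulo $t^r$. So it is obtained from a self-extension $E$ of $L^r$ by the substitution $\epsilon\mapsto t^r$, and $\delta(E)=\pi_r(L)$. By \eqref{eq:D}, we have $D_F=(u^r-t^r)^{\dd(Q,L)}$ up to a unit. This gives the formula for $\kappa_Q(E)$.
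\qed

\subsection{The dimension of $\Ext^1$}

\begin{thm}\label{thm:ext}
Let $V$ be a real simple module with prime factorization $V\cong\bigotimes_jT_j^{a_j}$, where the $T_j$ are pairwise non-isomorphic. Then $\delta$ maps $\Ext^1_\cC(V,V)$ isomorphically onto the space with basis $\{\,\pi_r(T_j)\,|\,1\le r\le a_j\,\}$. In particular,
\[
\dim\Ext^1_\cC(V,V)=\sum_ja_j,
\]
and $V$ is prime if and only if this dimension is one.
\end{thm}
\pf We first enlarge the family $(T_j)$, allowing $a_j=0$, so that it has the following properties.
\begin{itemize}
\item[(i)] It is a finite commuting family of real primes. Its highest monomials are multiplicatively independent, and they generate a group containing $m_L$ for every fundamental module $L$ such that $m_L$ divides $m_V$.
\item[(ii)] For each $k$, there is a real simple module $Q_k$ with $\dd(Q_k,T_j)=\delta_{jk}$ for all $j$.
\end{itemize}
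Modules from distinct components commute, so it suffices to do this when $V$ lies in some $\cS$. Complete the family to a cluster $T$ of $\cS$. Then (i) holds by Corollary \ref{cor:basis}. Choose $\widetilde\cS=\cC^{[a',b']}$ containing $\cS$ and the duals of the $T_j$, and complete $T$ to a cluster of $\widetilde\cS$. No $T_k$ is frozen in $\widetilde\cS$, since it does not commute with its dual. So Theorem \ref{thm:mutation} provides $Q_k=T'_k$ as in (ii).

By (i), the $\pi_r(T_j)$ are linearly independent. For $1\le r\le a_j$, the tensor product of $E_r(T_j,1)$ with the remaining factors of $V$ is a self-extension of $V$, and $\delta$ sends it to $\pi_r(T_j)$.

Conversely, let $E$ be any self-extension of $V$. By (i), we can write $\delta(E)$ as a finite sum
\[
\delta(E)=\sum_{j,r}\gamma_{j,r}\,\pi_r(T_j).
\]
Let $F=\bigotimes_{j,r}E_r(T_j,\gamma_{j,r})$, where the tensor product is taken over $\Bbbk[\epsilon]/(\epsilon^2)$. It is a self-extension of a monomial $T^c$. Then $E\ot T^c$ and $V\ot F$ are deformations of the simple module $V\ot T^c$ with the same Drinfeld polynomials. By Lemma \ref{lem:rigid}, they are isomorphic. So (ii) and Lemma \ref{lem:standard} give
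\[
\kappa_{Q_k}(E)=\kappa_{Q_k}(F)=-\sum_r\gamma_{k,r}\,u^{-r}.
\]
Since $\dd(Q_k,V)=a_k$, it follows from \eqref{eq:pole bound} that $\gamma_{k,r}=0$ for $r>a_k$. As $\delta$ is injective, this completes the proof.
\qed

\end{document}
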